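\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\K{{\mathbb K}}
\def\LL{{\mathbb L}}
\def\JJ{{\mathbb J}}
\def\Oc{{\mathcal O}}
\def\Ac{{\mathcal A}}
\def\Ec{{\mathcal E}}
\def\Fc{{\mathcal F}}
\def\Gc{{\mathcal G}}
\def\Hc{{\mathcal H}}
\def\Lc{{\mathcal L}}
\def\Mc{{\mathcal M}}
\def\Nc{{\mathcal N}}
\def\Qc{{\mathcal Q}}
\def\m{{\mathfrak m}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Der}{Der}
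\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\ord}{ord}

\title{Flat reflexive modules and log canonical surface singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a normal complex surface singularity is log canonical if and only if every reflexive module over it comes from a representation of the local fundamental group. Both conditions are also equivalent to every reflexive module having a connection, integrable or not. One implication settles a conjecture of Behnke on cusps and its extension by Gustavsen and Ile to all log canonical singularities, which were known in rank one. It is based on lattices that minimize the local Euler characteristic. The converse is obtained by pairing the Atiyah class with differential forms on ramified covers. Applications include a McKay type correspondence for cusps and examples of modules that have a connection but no integrable one.
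\end{abstract}

\noindent{\it Keywords:} reflexive module, connection, Atiyah class, log canonical singularity, cusp.

\noindent{\it MSC 2020:} primary 14B05; secondary 13C14, 14J17, 32S05.

\tableofcontents

\section{Introduction}

The algebraic McKay correspondence identifies the reflexive modules over a quotient surface singularity $\C^2/G$ with the representations of the finite group $G$ \cite{Herzog,AV,Esnault,Auslander}. One half of this construction makes sense for any normal surface singularity. A representation of the fundamental group of a punctured neighborhood of the singular point defines a flat vector bundle, and the holomorphic sections of this bundle form a reflexive, that is, maximal Cohen--Macaulay, module. Modules obtained in this way are called flat. They are exactly the reflexive modules that admit an integrable connection \cite{GI1}.

In general, there are not enough representations. For example, the link of $x^2+y^3+z^7=0$ is a homology sphere, so its fundamental group has no non-trivial characters, while the reflexive modules of rank one are parameterized by $\C$. On the other hand, Kahn \cite{KahnThesis} showed that all reflexive modules over a simple elliptic singularity are flat. The next singularities to consider are the cusps, such as
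$$
x^p+y^q+z^r+xyz=0,\qquad 1/p+1/q+1/r<1.
$$
In 1989, Behnke \cite{Behnke} conjectured that all reflexive modules over a cusp are flat. Gustavsen and Ile \cite{GI2} extended the conjecture to all log canonical surface singularities (see also \cite{EG} and the introduction to \cite{NR}).

We prove both conjectures, Theorem~\ref{thm-lc}. We also prove the converse in a strong form: a singularity that is not log canonical has a reflexive module with no connection at all, Theorem~\ref{thm-nonlc}. Together, these results characterize log canonical surface singularities by their modules, Theorem~\ref{thm-main}.

The following was known before. Besides the quotient and simple elliptic cases, Gustavsen and Ile \cite{GI2} treated quotients of simple elliptic singularities. N\'emethi and Romano-Vel\'azquez \cite{NR} proved both conjectures for modules of rank one and characterized the singularities over which all such modules are flat. Non-flat modules of rank one were constructed in \cite{DR,NR}. Rank one does not suffice for our converse: over a rational singularity, the class group is finite, and so all modules of rank one are flat. The reflexive modules over a cusp were classified by Kahn \cite{Kahn} and by Drozd, Greuel, and Kashuba \cite{DGK} in terms of full sheaves on a resolution. However, a full sheaf is not determined among all vector bundles by its restriction to the exceptional curve, and this classification does not directly produce connections.

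Our method for the direct implication is to replace the full sheaf by another extension of the module to the resolution, namely, one that minimizes the local Euler characteristic of Wahl \cite{Wahl93} and Langer \cite{Langer}. An argument with elementary modifications, in the manner of Langton \cite{Langton}, gives a vanishing theorem for this extension, Proposition~\ref{prop-lattice}. For simple elliptic and cusp singularities, it follows that the extension is determined by its restriction to the exceptional curve, where all vector bundles are known. The remaining log canonical singularities are handled by Galois descent.

For the converse, we pair the Atiyah class with endomorphism-valued $1$-forms, as in Atiyah's proof of Weil's criterion \cite{AtiyahC}. Applied to direct images of line bundles, this shows that, if all modules have connections, then the differentials of certain $1$-forms on ramified covers have no poles on a resolution, Proposition~\ref{prop-trace}. The main work is to construct a form that violates this condition. We obtain it by factoring a symmetric differential, whose existence follows from a Riemann--Roch estimate in the spirit of \cite{Wahl93}.

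Section~\ref{sec-statement} contains the statements, and Section~\ref{sec-prelim} fixes the notation. The tools for the two implications are developed in Sections~\ref{sec-lattices} and~\ref{sec-adapted}, respectively, and are put together in Section~\ref{sec-proofs}. In Section~\ref{sec-applications}, we parameterize the modules over a cusp by representations and give examples of non-integrable connections. The known results that we use on singularities, curves of genus one, and duality are stated in Appendix~\ref{sec-appendix}.

\section{Statement of the main results}\label{sec-statement}

\subsection{Log canonical case}

Let $(X,x)$ be a germ of a normal complex analytic surface with local ring $R$, and put $U:=X\setminus\{x\}$. Modules are assumed to be finitely generated, and representations to be complex and finite-dimensional.

\begin{definition}\label{def-conn}
A {\it connection} on a reflexive $R$-module $M$ is an $R$-linear map $\nabla:\Der_\C(R)\to\End_\C(M)$ such that
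$$
\nabla_\delta(am)=\delta(a)\,m+a\,\nabla_\delta(m),\qquad \delta\in\Der_\C(R),\ a\in R,\ m\in M.
$$
It is {\it integrable} if it preserves Lie brackets. A module with an integrable connection is called {\it flat}.
\end{definition}

A representation $\rho$ of $\pi_1(U)$ defines a local system $\LL$ on $U$. Denote the module of germs at $x$ of sections of $\Oc_U\otimes_\C\LL$ by $M(\rho)$ or $M(\LL)$. The flat modules are exactly the modules of this form (Section~\ref{sec-conn}).

\begin{theorem}\label{thm-lc}
Suppose that $(X,x)$ is log canonical. Then every reflexive $R$-module is isomorphic to $M(\rho)$ for a representation $\rho$ of $\pi_1(U)$ whose image has an abelian subgroup of finite index.
\end{theorem}

Theorem~\ref{thm-lc} is proved in Section~\ref{sec-prooflc}. For cusps, it is refined to a bijection in Proposition~\ref{prop-cusp}.

\subsection{Main results: general case}

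\begin{theorem}\label{thm-nonlc}
Suppose that $(X,x)$ is not log canonical. Then there exist a finite surjective morphism of normal surface germs $(Y,y)\to(X,x)$ and a reflexive $\Oc_{Y,y}$-module of rank one that, considered as an $R$-module, is reflexive and has no connection.
\end{theorem}

Theorem~\ref{thm-nonlc} is proved in Section~\ref{sec-proofnonlc}. Combining the two theorems, we obtain the following.

\begin{theorem}\label{thm-main}
For a normal complex surface singularity $(X,x)$, the following conditions are equivalent:
\begin{enumerate}
\item\label{it-lc} The singularity is log canonical.
\item\label{it-flat} Every reflexive $R$-module is flat.
\item\label{it-conn} Every reflexive $R$-module has a connection.
\end{enumerate}
\end{theorem}

\begin{remark}
We do not assume that $(X,x)$ is $\Q$-Gorenstein or weighted homogeneous. Also, the equivalence of conditions~\ref{it-flat} and~\ref{it-conn} does not hold module by module (Proposition~\ref{prop-nonint}).
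\end{remark}

\section{Connections and residues}\label{sec-prelim}

The material of this section is standard; see \cite{GI1} for connections and \cite{Laufer} for residues.

\subsection{Notation}

\begin{itemize}
\item A {\it singularity} is a germ $(X,x)$ of a normal complex analytic surface. Denote the maximal ideal of $R=\Oc_{X,x}$ by $\m$ and the fraction field of $R$ by $\K_X$.
\item We also write $X$ for a small contractible Stein representative, which we shrink when needed. Sections and cohomology over $U$ or over a resolution are understood in the limit over such representatives.
\item Given a resolution $\mu:S\to X$, denote its reduced exceptional curve by $E$ and identify $S\setminus E$ with $U$. The surface $S$ retracts onto $E$, and $H^2$ vanishes for coherent sheaves on $S$.
\item A {\it cover} is a finite surjective morphism of singularities $\pi:(Y,y)\to(X,x)$. We put $V:=Y\setminus\{y\}$. Covers correspond to finite extensions of $\K_X$.
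\item A cover is {\it quasi-\'etale} if $V\to U$ is \'etale. Such covers correspond to subgroups of finite index in $\pi_1(U)$.
\end{itemize}

\subsection{Connections}\label{sec-conn}

A reflexive module $M$ defines a vector bundle $M_U$ on $U$, and $M=H^0(U,M_U)$. The vector bundles obtained in this way are those that extend to coherent sheaves on $X$. Since $\Der_\C(R)=H^0(U,T_U)$, a connection on $M$ is the same as a holomorphic connection on $M_U$, and the two notions of integrability agree. Thus, $M$ has a connection if and only if the Atiyah class of $M_U$ vanishes, and $M$ is flat if and only if $M_U\cong\Oc_U\otimes\LL$ for a local system $\LL$. Conversely, any bundle $\Oc_U\otimes\LL$ extends to a resolution by \cite{Deligne}, so $M(\LL)$ is a reflexive module.

\subsection{Residues}\label{sec-res}

Choose $f_1,f_2\in\m$ whose only common zero is $x$. The sets $U_a:=\{f_a\ne0\}$, $a=1,2$, form a Stein covering of $U$. Hence, classes in $H^1$ of a vector bundle on $U$ are represented by sections over $U_{12}:=U_1\cap U_2$. For a holomorphic $2$-form $\sigma$ on $U_{12}$, put
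$$
\Res_X(\sigma):=\frac{1}{(2\pi i)^2}\int_{|f_1|=\varepsilon_1,\ |f_2|=\varepsilon_2}\sigma
$$
for small general $\varepsilon_1,\varepsilon_2>0$. The residue vanishes on exact forms and on forms that extend holomorphically to $U_1$ or to $U_2$. On a cover $\pi:Y\to X$, we use the same functions $f_1,f_2$, so that $\Res_Y=\Res_X\circ\Tr_\pi$.

\section{Lattices in reflexive modules}\label{sec-lattices}

\subsection{Minimal lattices}

In this subsection, $(X,x)$ is any singularity, $\mu:S\to X$ is a resolution, and $M$ is a reflexive module. Put $\Mc:=\Oc_S(*E)\otimes\mu^*M$, where $\Oc_S(*E)$ is the sheaf of meromorphic functions with poles along $E$.

\begin{definition}
A {\it lattice} in $M$ is a coherent $\Oc_S$-submodule $\Fc\subset\Mc$ that coincides with $M_U$ on $U$. Its {\it local Euler characteristic} is the non-negative integer
$$
h(\Fc):=\dim M/H^0(S,\Fc)+\dim H^1(S,\Fc).
$$
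\end{definition}

Any vector bundle $\Fc$ on $S$ with an identification $\Fc|_U\cong M_U$ is a lattice, because $H^0(S,\Fc)$ has finite colength in $M$. Given lattices $\Fc'\subset\Fc$, the quotient is supported on $E$, and the long exact sequence of cohomology gives
\begin{equation}\label{eq-h}
h(\Fc')-h(\Fc)=\chi(\Fc/\Fc').
\end{equation}

\begin{proposition}\label{prop-lattice}
There is a locally free lattice $\Fc$ in $M$ such that
$$
\Hom\big(\Fc|_E,\Fc(E)|_E\big)=0.
$$
\end{proposition}

\begin{proof}
Let $h_0$ be the least value of $h$, and call a lattice {\it optimal} if it attains this value. By~\eqref{eq-h}, passing to the double dual of a lattice $\Fc$ lowers $h$ by the length of $\Fc^{\vee\vee}/\Fc$. Hence, optimal lattices are reflexive, and so locally free.

For an optimal lattice $\Fc$, we have $\m^{h_0}M\subset H^0(S,\Fc)$. Therefore, $\Fc$ contains the lattice $\Fc_0$ generated by $\m^{h_0}M$. Choose an optimal $\Fc$ for which the sum of the generic lengths of $\Fc/\Fc_0$ along the components of $E$ is least. An optimal lattice contained in $\Fc$ then agrees with $\Fc$ outside finitely many points. Since both are locally free, they are equal.

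Now consider a morphism $\Fc\to\Fc(E)/\Fc$. Let $\Fc'$ be its kernel and $\Qc=\Fc''/\Fc$ be its image. Both $\Fc'$ and $\Fc''$ are lattices, and $\Fc/\Fc'\cong\Qc$. By~\eqref{eq-h},
$$
h(\Fc')=h_0+\chi(\Qc),\qquad h(\Fc'')=h_0-\chi(\Qc).
$$
Neither number is less than $h_0$, whence $\chi(\Qc)=0$ and $\Fc'$ is optimal. Thus, $\Fc'=\Fc$ and the morphism is zero.
\end{proof}

\subsection{Extension from the exceptional curve}

In this subsection, $X$ is simple elliptic or a cusp, and $S$ is its minimal resolution. We use the properties listed in Appendix~\ref{app-lc}. The next lemma plays the role that Kahn's reduction to the exceptional cycle \cite{Kahn} plays for full sheaves.

\begin{lemma}\label{lem-lift}
Let $\Fc$ and $\Fc'$ be vector bundles on $S$, and put $\Gc:=\Fc|_E$. Suppose that $\Hom(\Gc,\Gc(E))=0$. Then any isomorphism $\Fc'|_E\to\Gc$ extends to an isomorphism $\Fc'\to\Fc$.
\end{lemma}

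\begin{proof}
The line bundle $\Oc_E(-E)$ has non-negative degree on each component and positive total degree. We claim that it has a section $t$ that is non-zero on every component. This is clear if $E$ is elliptic. If $E$ is a cycle, choose an effective divisor of the same multidegree supported at smooth points. Moving one of its points along the smooth part of its component runs through all of $\Pic^0(E)\cong\C^*$, which proves the claim.

Multiplication by $t^{k-1}$ embeds $\Gc(kE)$ into $\Gc(E)$. Hence, $\Hom(\Gc,\Gc(kE))=0$ for all $k\geq1$. Since $\omega_E\cong\Oc_E$, Serre duality gives
$$
H^1\big(E,{\mathcal E}nd(\Gc)(-kE)\big)=0,\qquad k\geq1.
$$
Put $\Hc:={\mathcal H}om(\Fc',\Fc)$, so that $\Hc|_E\cong{\mathcal E}nd(\Gc)$. By the theorem on formal functions, $H^1(S,\Hc(-E))=0$. Thus, the given isomorphism lifts to a section of $\Hc$, which is invertible near $E$.
\end{proof}

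\begin{lemma}\label{lem-line}
Every line bundle on $E$ extends to $S$. For every line bundle $\Lc$ on $S$, there are a local system $\JJ$ of rank one on $S$ and a line bundle $T$ of finite order on $U$ such that $\Lc|_U\cong T\otimes_\C\JJ|_U$.
\end{lemma}

\begin{proof}
The first statement follows from the exponential sequences on $S$ and $E$, because $H^1(S,\Oc_S)\to H^1(E,\Oc_E)$ is surjective, $H^2(S,\Z)=H^2(E,\Z)$, and $H^2(S,\Oc_S)=0$.

Since the intersection form on $E$ is non-degenerate, there are $n\geq1$ and an exceptional divisor $D$ such that $\Lc^n(-D)$ has degree zero on every component of $E$. Its first Chern class vanishes, so it is the exponential of a class in $H^1(S,\Oc_S)$. This class comes from some $c\in H^1(S,\C)$. Take $\JJ$ to be the exponential of $c/n$. Then $T:=(\Lc\otimes\JJ^{-1})|_U$ satisfies $T^n\cong\Oc_U$.
\end{proof}

\subsection{Unramified modules}

\begin{definition}
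A reflexive module over a simple elliptic or cusp singularity is {\it unramified} if it is isomorphic to $M(\JJ|_U)$ for a local system $\JJ$ on the minimal resolution.
\end{definition}

\begin{remark}\label{rem-pullback}
The pullback of an unramified module to a quasi-\'etale cover is unramified. Indeed, the induced meromorphic map between the minimal resolutions becomes holomorphic after blowing up points, and this does not change the fundamental group.
\end{remark}

\begin{proposition}\label{prop-potential}
Let $X$ be simple elliptic or a cusp. Then every reflexive module $M$ becomes unramified on some quasi-\'etale cover of $X$.
\end{proposition}

\begin{proof}
Let $\Fc$ be a lattice on the minimal resolution $S$ as in Proposition~\ref{prop-lattice}. By Theorem~\ref{thm-bundles},
$$
\Fc|_E\cong\bigoplus_i p_{i*}(\Lc_i\otimes_\C\JJ_i),
$$
where $p_i:E_i\to E$ are connected finite \'etale covers, $\Lc_i$ are line bundles, and $\JJ_i$ are local systems on $E_i$. Since $S$ retracts onto $E$, each $p_i$ extends to a finite \'etale cover $S_i\to S$, and $\JJ_i$ extends to $S_i$. The surface $S_i$ is the minimal resolution of a quasi-\'etale cover $X_i$ of $X$, which is again simple elliptic or a cusp. By Lemma~\ref{lem-line}, $\Lc_i$ extends to $S_i$ as well. Keeping the same notation for the extensions and applying Lemma~\ref{lem-lift}, we obtain
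$$
\Fc\cong\bigoplus_i p_{i*}(\Lc_i\otimes_\C\JJ_i)\quad\text{on }S.
$$

Put $W_i:=S_i\setminus E_i$. By Lemma~\ref{lem-line}, the restriction of $\Lc_i\otimes\JJ_i$ to $W_i$ has the form $T_i\otimes\JJ'_i$, where $T_i$ has finite order and $\JJ_i'$ is a local system on $S_i$. Each $T_i$ becomes trivial on a connected finite \'etale cover of $W_i$. Let $V\to U$ be a connected finite Galois cover that dominates all these covers. Then every morphism $\tau:V\to W_i$ over $U$ trivializes $T_i$. Therefore, the pullback of $M_U$ to $V$ is
$$
\bigoplus_i\ \bigoplus_{\tau:V\to W_i}\Oc_V\otimes_\C\tau^*\JJ'_i,
$$
which is unramified by Remark~\ref{rem-pullback}.
\end{proof}

\begin{lemma}\label{lem-unique}
Let $X$ be simple elliptic or a cusp, with minimal resolution $S$. Let $\Fc$ and $\Fc'$ be lattices in the same module $M$, each isomorphic to the bundle associated with a local system on $S$. Then $\Hom(\Fc|_E,\Fc'(kE)|_E)=0$ for all $k\geq1$, and $\Fc=\Fc'$.
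\end{lemma}

\begin{proof}
The group $\pi_1(S)=\pi_1(E)$ is abelian. Hence, $\Fc|_E$ and $\Fc'|_E$ are iterated extensions of line bundles of multidegree zero. The twist of such a line bundle by $kE$ has non-positive degree on every component of $E$ and negative degree on some component. Since $E$ is connected and reduced, it has no sections. This proves the vanishing.

Let $k\geq0$ be least such that $\Fc\subset\Fc'(kE)$. If $k\geq1$, the inclusion induces a non-zero morphism $\Fc|_E\to\Fc'(kE)|_E$, which is impossible. Thus, $\Fc\subset\Fc'$, and we conclude by symmetry.
\end{proof}

\begin{proposition}\label{prop-descent}
Let $Y\to X$ be a Galois quasi-\'etale cover with $Y$ simple elliptic or a cusp. Let $M$ be a reflexive module over $X$ whose pullback to $Y$ is unramified. Then $M\cong M(\LL)$ for a local system $\LL$ on $U$ whose pullback to $V$ extends to the minimal resolution of $Y$.
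\end{proposition}

\begin{proof}
In this proof, $S$ is the minimal resolution of $Y$, with exceptional curve $E$. The Galois group $G$ acts on $S$ and on the pullback of $M$. By assumption, this pullback has a lattice $\Fc\cong\Oc_S\otimes\JJ$. By Lemma~\ref{lem-unique}, $G$ preserves $\Fc$. Averaging the flat connection of $\Fc$ over $G$, we obtain a $G$-invariant holomorphic connection on $\Fc$.

The new connection need not be integrable on $S$, but it is integrable along each branch of $E$. Let $\JJ'\subset\Fc|_E$ be the sheaf of sections that are horizontal on every branch. At a node, a section of $\Fc|_E$ is a pair of sections on the two branches with a common value, and each value is taken by exactly one horizontal pair. Hence, $\JJ'$ is a $G$-equivariant local system on $E$ with $\Oc_E\otimes\JJ'=\Fc|_E$.

Restriction from $S$ to $E$ is an equivalence on local systems, so $\JJ'$ extends to a $G$-equivariant local system on $S$. By Lemmas~\ref{lem-unique} and~\ref{lem-lift}, the identification over $E$ extends to an isomorphism $\Oc_S\otimes\JJ'\to\Fc$. Its average over $G$ has the same restriction to $E$, and so is an equivariant isomorphism near $E$. Restricting it to $V$ and descending to $U$, we obtain the required $\LL$.
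\end{proof}

\section{Adapted differential forms}\label{sec-adapted}

\subsection{A trace formula}

The following terminology is borrowed from \cite{CP}.

\begin{definition}
Let $\pi:Y\to X$ be a cover. An {\it adapted form} on $Y$ is a section over $V$ of the subsheaf $\pi^*\Omega^1_U\subset\Omega^1_V$. An {\it adapted symmetric differential} is a section over $V$ of $\Sym^m\pi^*\Omega^1_U$ for some $m\geq1$.
\end{definition}

\begin{proposition}\label{prop-trace}
Let $\pi:Y\to X$ be a cover such that every reflexive $\Oc_{Y,y}$-module of rank one has a connection when considered as an $R$-module. Then, for any adapted form $\varphi$ on $Y$, the $2$-form $d\varphi$ extends holomorphically to every resolution $S$ of $Y$.
\end{proposition}

\begin{proof}
Take $\xi\in H^1(S,\Oc_S)$, and represent its restriction to $V$ by a holomorphic function on $\pi^{-1}(U_{12})$, also denoted by $\xi$. Let $N$ be the line bundle on $V$ with transition function $g:=e^\xi$. It extends to $S$, so it defines a reflexive $\Oc_{Y,y}$-module. The morphism $V\to U$ is finite and flat. Hence,
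$$
\Ac:=\pi_*\Oc_V\quad\text{and}\quad\Nc:=\pi_*N
$$
are vector bundles on $U$, and both have connections by assumption.

Fix a connection $\nabla$ on $\Ac$. The bundle $\Nc$ is glued from $\Ac|_{U_1}$ and $\Ac|_{U_2}$ by multiplication by $g$. Thus, a connection on $\Nc$ is given by operators $\nabla+B_a$ on $U_a$, $a=1,2$, where $B_a$ is a holomorphic $1$-form with values in ${\mathcal E}nd(\Ac)$, and
$$
B_2-g^{-1}B_1g=g^{-1}[\nabla,g]\quad\text{on }U_{12}.
$$
An adapted form $\varphi$ is a section of $\Ac\otimes\Omega^1_U$. Acting by multiplication, it defines a $1$-form on $U$ with values in ${\mathcal E}nd(\Ac)$ that commutes with $g$. Therefore,
\begin{equation}\label{eq-trace}
\tr(B_2\wedge\varphi)-\tr(B_1\wedge\varphi)=\tr\big(g^{-1}[\nabla,g]\wedge\varphi\big).
\end{equation}
Near a point over which $\pi$ is \'etale, the sheets of $\pi$ give a basis of $\Ac$ in which $g$ and $\varphi$ are diagonal. Writing $\nabla=d+A$ in this basis, we have
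$$
g^{-1}[\nabla,g]=g^{-1}dg+g^{-1}Ag-A,
$$
and $g^{-1}Ag-A$ has zero diagonal. Hence, the right-hand side of~\eqref{eq-trace} equals $\Tr_\pi(d\xi\wedge\varphi)$.

Each term on the left-hand side of~\eqref{eq-trace} is holomorphic on $U_1$ or on $U_2$, and so has zero residue. It follows that
$$
\Res_Y(\xi\,d\varphi)=-\Res_Y(d\xi\wedge\varphi)=0.
$$
This holds for every $\xi\in H^1(S,\Oc_S)$, so $d\varphi$ extends to $S$ by Theorem~\ref{thm-duality}.
\end{proof}

\subsection{Symmetric differentials with poles}

Let $F$ be an exceptional curve on a resolution of a singularity $Y$. We call a positive multiple $v$ of $\ord_F$ an {\it exceptional valuation} of $\K_Y$. Let $\Oc_v$ be its valuation ring. The forms $dh/h$, $h\in\K_Y^*$, generate an $\Oc_v$-module $\Lambda_v$, which is the module of $1$-forms with a logarithmic pole along $F$. It is free with basis $dt/t$, $du/u$, where $t$ is a uniformizer and $u$ is a unit that is non-constant on $F$.

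For a meromorphic section $s$ of $\Sym^m\Omega^1$ or of $\Omega^2$, let $v(s)$ be the least value of $v$ on the coefficients of $s$ in a basis of $\Sym^m\Lambda_v$ or of $\wedge^2\Lambda_v$, respectively. Thus, $v(s)<0$ means that the pole of $s$ along $F$ is worse than logarithmic. By Gauss's lemma, $v$ is additive on products of symmetric differentials.

An exceptional valuation extends to an exceptional valuation on any cover of $Y$, and the above basis remains a basis there. We always fix such an extension and denote it by the same letter. The numbers $v(s)$ do not change under this operation.

\begin{proposition}\label{prop-sym}
Suppose that $X$ is not log canonical. Then there exist a cover $Y\to X$, an exceptional valuation $v$ of $\K_Y$, and an adapted symmetric differential $s$ on $Y$ with $v(s)<0$.
\end{proposition}

\begin{proof}
By \cite[Theorem~3.8]{Artin}, we may assume that $X$ is a normal affine algebraic surface whose only singular point is $x$. We work algebraically and pass to analytic germs at the end. The proof has three steps.

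\medskip\noindent{\it Step 1. A nef vector bundle.}
Let $X'\to X$ and $E'$ be as in Theorem~\ref{thm-dlt}. Choose $N\geq1$ such that $NE'$ is a Cartier divisor, and a rational function $h$ whose divisor equals $NE'$ near each of the finitely many singular points of $X'$. Let $g:Y'\to X'$ be the normalization of $X'$ in the field generated by an $N$-th root of $h$.

Near a singular point of $X'$, consider the chart $\C^2\to\C^2/\mu_n$ from Theorem~\ref{thm-dlt}. There, $h$ is the product of $z_1^N$ and a unit. The unit has an analytic $N$-th root, and $\mu_n$ acts faithfully on $z_1$. Hence, at each point over this singular point, $g$ is analytically isomorphic to the chart.

Define $\Ec$ to be the reflexive pullback of $\Omega^1_{X'}(\log E')$ to $Y'$. This is an orbifold cotangent bundle, as used in \cite{Miyaoka}. Over the smooth locus of $X'$, it is the pullback of a vector bundle, and in the above charts it has the basis $dz_1/z_1$, $dz_2$. Thus, $\Ec$ is locally free of rank two. Its determinant is $\Q$-linearly equivalent to $g^*(K_{X'}+E')$.

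Let $\Gamma$ be a component of $g^{-1}(E')$. At the generic point of $\Gamma$, we have $\Ec=\Omega^1_{Y'}(\log\Gamma)$. The residue along $g(\Gamma)$ defines a surjection $\Ec|_\Gamma\to\Oc_\Gamma$. Its kernel is a line bundle of degree $g^*(K_{X'}+E')\cdot\Gamma\geq0$. An extension of nef bundles is nef, so $\Ec|_\Gamma$ is nef. Fix a component $\Gamma$ on which the degree is positive.

Let $Y$ be the normalization of $X$ in the function field of $Y'$, and let $y\in Y$ be the image of $\Gamma$. Replace $Y$ by an affine neighborhood of $y$ that contains no other point over $x$ and is smooth away from $y$, and restrict $Y'$ accordingly. Let $W\to Y'$ be the minimal resolution, and denote the pullback of $\Ec$ to $W$ by the same letter. Then $W$ is a resolution of $Y$, the bundle $\Ec$ is nef on all exceptional curves, and $\Ec$ coincides with the pullback of $\Omega^1_U$ away from these curves. For the strict transform $Z\subset W$ of $\Gamma$, we have
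$$
c:=\det\Ec\cdot Z>0.
$$

\medskip\noindent{\it Step 2. A bound for $H^1$.}
Choose an effective exceptional divisor $D$ on $W$ such that $-D-K_W-\det\Ec$ is ample over $Y$. Let $p:P\to W$ be the projectivization of $\Ec$, normalized by $p_*\Oc_P(m)=\Sym^m\Ec$. For $m\geq0$, we have
$$
\Oc_P(m)\otimes p^*\Oc_W(-D)\cong\omega_P\otimes\Oc_P(m+2)\otimes p^*\Oc_W(-D-K_W-\det\Ec).
$$
Since $\Ec$ is nef over $Y$, the product of the last two factors is ample over $Y$. The relative Kodaira vanishing theorem gives $H^1(W,\Sym^m\Ec(-D))=0$. Therefore,
\begin{equation}\label{eq-h1}
\dim H^1(W,\Sym^m\Ec)\leq\dim H^1\big(p^{-1}(D),\Oc_P(m)\big)\leq Cm^2
\end{equation}
for a constant $C$ and all $m\geq1$, because $p^{-1}(D)$ is a projective scheme of dimension two.

\medskip\noindent{\it Step 3. Counting sections.}
Fix an integer $k>2C/c$, and put $\Qc_m:=\Sym^m\Ec(kZ)/\Sym^m\Ec$. This sheaf has a filtration with quotients $\Sym^m\Ec(iZ)|_Z$, $1\leq i\leq k$. By Riemann--Roch on $Z$,
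$$
\chi(\Qc_m)=(m+1)\sum_{i=1}^k\Big(\frac{mc}{2}+iZ^2+\chi(\Oc_Z)\Big)=\frac{kc}{2}\,m^2+O(m).
$$
Comparing with~\eqref{eq-h1}, we see that, for large $m$, the boundary map
$$
H^0(W,\Qc_m)\to H^1(W,\Sym^m\Ec)
$$
is not injective. Hence, there is a section $s$ of $\Sym^m\Ec(kZ)$ that is not a section of $\Sym^m\Ec$. It is an adapted symmetric differential. Since $\Ec=\Omega^1_W(\log Z)$ at the generic point of $Z$, we have $v(s)<0$ for $v=\ord_Z$.
\end{proof}

\subsection{From symmetric differentials to 1-forms}

The relation between the poles of a form and those of its differential was studied in \cite{vSS}. In our setting, the freedom to pass to further covers gives a direct argument.

\begin{proposition}\label{prop-form}
Let $s$ be an adapted symmetric differential on a cover $Y$ of $X$, and let $v$ be an exceptional valuation with $v(s)<0$. Then, on some cover of $Y$, there is an adapted form $\varphi$ with $v(d\varphi)<0$.
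\end{proposition}

\begin{proof}
First, we find an adapted form $\psi$ with $v(\psi)<0$. The differential $s$ is a binary form with coefficients in $\K_Y$. Replacing $Y$ by a cover, we may assume that
$$
s=\varphi_1\cdots\varphi_m,
$$
where the $\varphi_i$ are meromorphic sections of $\pi^*\Omega^1_U$. Let $D_i$ be the Weil divisor on $Y$ that records the orders of $\varphi_i$, as a section of this bundle, along the curves through $y$. By Gauss's lemma, $\sum_iD_i$ is the divisor of $s$, which is effective.

Rescale $v$ so that $v=\ord_F$ for a curve $F$ on a resolution $\nu:S\to Y$. Let $\nu^*D_i$ be Mumford's pullback \cite{Mumford}, that is, the $\Q$-divisor with direct image $D_i$ and zero intersection with all exceptional curves. This pullback is additive and preserves effectivity. Hence, the coefficients $a_i$ of $F$ in $\nu^*D_i$ satisfy
$$
\sum_ia_i\geq0>v(s)=\sum_iv(\varphi_i).
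$$
Fix $i$ with $v(\varphi_i)<a_i$.

Let $A$ be an effective exceptional divisor such that $-A$ is ample over $Y$, and let $a$ be the coefficient of $F$ in $A$. Choose a rational $\varepsilon>0$ with $v(\varphi_i)-a_i+\varepsilon a<0$. The $\Q$-divisor $\nu^*D_i-\varepsilon A$ is ample over $Y$. Therefore, some multiple $n(\nu^*D_i-\varepsilon A)$ is integral and has a section that does not vanish identically on $F$. This gives $f\in\K_Y^*$ with
$$
\Div_Y(f)+nD_i\geq0,\qquad v(f)=-n(a_i-\varepsilon a).
$$
On the cover defined by an $n$-th root of $f$, put $\psi:=f^{1/n}\varphi_i$. As a section of the pullback of $\Omega^1_U$, it has no poles along curves, so it is an adapted form. Moreover, $v(\psi)=v(\varphi_i)-a_i+\varepsilon a<0$. We replace $Y$ by this cover.

Next, we pass to the differential. The forms $dh/h$ with $0\ne h\in\Oc_{Y,y}$ generate $\Lambda_v$, and the wedge product is a perfect pairing on $\Lambda_v$. Hence, for one such $h$, we have $v\big((dh/h)\wedge\psi\big)=v(\psi)$. Choose $l\geq1$ with $v(h)/l+v(\psi)<0$, and pass to the cover defined by $w:=h^{1/l}$. Both $\psi$ and $w\psi$ are adapted forms, and
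$$
d(w\psi)-w\,d\psi=\frac{w}{l}\,\frac{dh}{h}\wedge\psi.
$$
The right-hand side has negative value, while $v(w)\geq0$. Thus, $v(d\psi)<0$ or $v(d(w\psi))<0$.
\end{proof}

\section{Proofs of the main results}\label{sec-proofs}

\subsection{Proof of Theorem~\ref{thm-lc}}\label{sec-prooflc}

Let $M$ be a reflexive module. Suppose first that $X$ is log terminal, so that $X=\C^2/G$ with $G$ acting freely outside the origin. This case is classical. The reflexive pullback of $M$ to $\C^2$ is free, and a $G$-equivariant lifting of its fiber at the origin identifies it with $\Oc\otimes\rho$ for a representation $\rho$ of $G=\pi_1(U)$. Hence, $M\cong M(\rho)$.

Now suppose that $X$ is not log terminal. By Theorem~\ref{thm-class}, it has a quasi-\'etale cover $X_1$ that is simple elliptic or a cusp. By Proposition~\ref{prop-potential}, the pullback of $M$ becomes unramified on a quasi-\'etale cover $Y_1$ of $X_1$. Let $Y\to X$ be a Galois quasi-\'etale cover that dominates $Y_1$. Then $Y$ is simple elliptic or a cusp, and the pullback of $M$ to $Y$ is unramified by Remark~\ref{rem-pullback}.

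By Proposition~\ref{prop-descent}, we have $M\cong M(\rho)$, where the restriction of $\rho$ to $\pi_1(V)$ factors through the fundamental group of the minimal resolution of $Y$. The latter group is $\Z$ or $\Z^2$, and $\pi_1(V)$ has finite index in $\pi_1(U)$. This completes the proof.

\subsection{Proofs of Theorems~\ref{thm-nonlc} and~\ref{thm-main}}\label{sec-proofnonlc}

Suppose that $X$ is not log canonical. By Propositions~\ref{prop-sym} and~\ref{prop-form}, there exist a cover $Y\to X$, an adapted form $\varphi$ on $Y$, and an exceptional valuation $v$ with $v(d\varphi)<0$. In particular, $d\varphi$ has a pole on a resolution of $Y$. By Proposition~\ref{prop-trace}, some reflexive $\Oc_{Y,y}$-module of rank one has no connection as an $R$-module. It has depth two, so it is reflexive over $R$. This proves Theorem~\ref{thm-nonlc}.

In Theorem~\ref{thm-main}, condition~\ref{it-lc} implies condition~\ref{it-flat} by Theorem~\ref{thm-lc}, and condition~\ref{it-flat} clearly implies condition~\ref{it-conn}. Finally, condition~\ref{it-conn} implies condition~\ref{it-lc} by Theorem~\ref{thm-nonlc}.

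\section{Cusps and non-integrable connections}\label{sec-applications}

\subsection{McKay correspondence for cusps}

Let $X$ be a cusp. Its link is a torus bundle over a circle \cite{Neumann}, and
$$
\pi_1(U)=\Lambda\rtimes\Z,\qquad\Lambda\cong\Z^2,
$$
where the generator of $\Z$ acts by a matrix $A\in{\rm SL}_2(\Z)$ of trace greater than two.

\begin{proposition}\label{prop-cusp}
The assignment $\rho\mapsto M(\rho)$ is a bijection between isomorphism classes of representations of $\pi_1(U)$ with $\rho(\Lambda)$ finite and isomorphism classes of reflexive modules.

Consequently, the indecomposable reflexive modules are parameterized by triples $(O,\lambda,m)$, where $O$ is an orbit of $A$ on the characters of $\Lambda$ of finite order, $\lambda\in\C^*$, and $m\geq1$. The corresponding module has rank $m|O|$.
\end{proposition}

\begin{proof}
For $k\geq1$, the subgroup $(A^k-1)\Lambda$ has finite index in $\Lambda$. Hence, the commutator subgroup of any subgroup of finite index in $\pi_1(U)$ has finite index in $\Lambda$. Thus, the representations given by Theorem~\ref{thm-lc} have $\rho(\Lambda)$ finite, which proves surjectivity.

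Suppose that $\rho(\Lambda)$ and $\rho'(\Lambda)$ are finite and $M(\rho)\cong M(\rho')$. Choose $n$ such that both representations are trivial on $n\Lambda$, and $k$ with $A^k\equiv1\pmod n$. The normal subgroup $n\Lambda\rtimes k\Z$ defines a Galois quasi-\'etale cover $Y\to X$. The abelianization of this subgroup has rank one. Therefore, $Y$ is a cusp, and the fundamental group of its minimal resolution $S$ is the quotient $k\Z$. So, $\rho$ and $\rho'$ define Galois-equivariant local systems $\JJ$ and $\JJ'$ on $S$.

By Lemma~\ref{lem-unique}, the isomorphism of modules extends to an equivariant isomorphism $\Oc_S\otimes\JJ\to\Oc_S\otimes\JJ'$. Its restriction to the exceptional curve is horizontal, because all components of this curve are rational. Hence, $\JJ$ and $\JJ'$ are equivariantly isomorphic, and $\rho\cong\rho'$.

The bijection preserves direct sums. An indecomposable representation with $\rho(\Lambda)$ finite is induced from an eigenspace of $\Lambda$, whose character has a finite orbit $O$. The generator of $|O|\Z$ acts on this eigenspace by a single Jordan block, of size $m$ and eigenvalue $\lambda$. This gives the parameterization.
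\end{proof}

\subsection{Connections that cannot be made integrable}

\begin{proposition}\label{prop-nonint}
Let $X=\{f=0\}\subset\C^3$ be an isolated singularity that is not weighted homogeneous in any coordinates and whose link is a rational homology sphere. Then there is a reflexive module of rank one that has a connection but is not flat.
\end{proposition}

\begin{proof}
Let $\sigma$ be the Poincar\'e residue of $dz_1\wedge dz_2\wedge dz_3/f$, which generates $H^0(U,\Omega^2_U)$. Rational double points are weighted homogeneous, so $X$ is not rational and $\sigma$ does not extend to a resolution $S$. By Theorem~\ref{thm-duality}, there is $\xi\in H^1(S,\Oc_S)$ such that
$$
\Res_X(\xi a\sigma)=a(x)\quad\text{for all }a\in R.
$$

Any $1$-form $\eta$ on $U$ is the contraction of $\sigma$ with a derivation $\delta$ of $R$. Lift $\delta$ to a vector field $\tilde\delta$ on $\C^3$, so that $\tilde\delta(f)=bf$. Then
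$$
d\eta=(\Div\tilde\delta-b)\,\sigma.
$$
By the theorem of Scheja and Wiebe \cite{SW}, a normal surface singularity with a derivation that acts non-nilpotently on $\m/\m^2$ is weighted homogeneous. Hence, the linear part of $\tilde\delta$ is nilpotent, and $\Div\tilde\delta$ vanishes at $x$. The initial form of $f$ is an eigenvector of this linear part with eigenvalue $b(x)$, so $b(x)=0$ as well. Therefore,
$$
\Res_X(d\xi\wedge\eta)=-\Res_X(\xi\,d\eta)=0
$$
for all $\eta$. By Theorem~\ref{thm-duality} applied to $\Omega^1_S$, the class $d\xi$ vanishes in $H^1(U,\Omega^1_U)$. This is the Atiyah class of the line bundle $e^\xi$ on $U$, which thus has a connection.

On the other hand, $\xi|_U\neq0$ and $H^1(U,\Z)=0$, so $e^\xi$ has infinite order in $\Pic(U)$. Since $H_1(U,\Z)$ is finite, all flat line bundles on $U$ have finite order.
\end{proof}

\begin{example}
The singularity $x^2+y^3+z^7+yz^5=0$ is the member of Arnold's family $E_{12}$ that is not weighted homogeneous. Its link is an integral homology sphere and its geometric genus is one, so its class group is $H^1(S,\Oc_S)\cong\C$. By the above proof, every reflexive module of rank one has a connection, and only the free one is flat.
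\end{example}

\appendix
\section{Appendix}\label{sec-appendix}

\subsection{Log canonical singularities}\label{app-lc}

Take a resolution whose exceptional curve has simple normal crossings, and write $K_S\equiv\sum_ia_iE_i$ numerically. The singularity is {\it log canonical} if all $a_i\geq-1$, and {\it log terminal} if all $a_i>-1$. For surfaces, this agrees with the usual definition; see \cite[Section~4.1]{KM}.

A singularity is {\it simple elliptic} if the exceptional curve $E$ of its minimal resolution $S$ is a smooth elliptic curve. It is a {\it cusp} if $E$ is a cycle of rational curves, which may be an irreducible nodal curve. In both cases:
\begin{itemize}
\item We have $\omega_S\cong\Oc_S(-E)$. Hence, $\omega_E\cong\Oc_E$, and $-E$ has non-negative degree on each component of $E$.
\item We have $H^1(S,\Oc_S(-E))=0$ by Grauert--Riemenschneider vanishing. Hence, $H^1(S,\Oc_S)=H^1(E,\Oc_E)$, and $H^1(S,\C)\to H^1(S,\Oc_S)$ is surjective.
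\item The group $\pi_1(S)=\pi_1(E)$ is $\Z^2$ in the first case and $\Z$ in the second.
\end{itemize}

\begin{theorem}[{\cite[Section~9]{Kawamata}, \cite[Section~4.1, Proposition~5.20]{KM}}]\label{thm-class}
A log terminal surface singularity is a quotient of $\C^2$ by a finite group acting freely outside the origin. A log canonical surface singularity that is not log terminal has a quasi-\'etale cover that is simple elliptic or a cusp. A quasi-\'etale cover of a simple elliptic or cusp singularity is again simple elliptic or a cusp.
\end{theorem}

The next statement is obtained by running the relative minimal model program for $K_S+E$ on a resolution with simple normal crossings. The description of the singular points of the resulting divisorially log terminal pair is \cite[Theorem~4.15]{KM}. The last assertion holds because, otherwise, the discrepancies of $X$ would be those of the log canonical pair $(X',E')$.

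\begin{theorem}\label{thm-dlt}
Let $X$ be a normal algebraic surface whose only singular point $x$ is not log canonical. Then there is a projective birational morphism $X'\to X$ from a normal surface, which is an isomorphism over $X\setminus\{x\}$ and whose reduced exceptional curve $E'$ has the following properties:
\begin{enumerate}
\item On the smooth locus of $X'$, the curve $E'$ has simple normal crossings.
\item At each singular point, $(X',E')$ is analytically isomorphic to $(\C^2,\{z_1=0\})/\mu_n$, where $\mu_n$ acts with weights $(1,q)$ and $\gcd(n,q)=1$.
\item The divisor $K_{X'}+E'$ has non-negative degree on every component of $E'$ and positive degree on some component.
\end{enumerate}
\end{theorem}

\subsection{Vector bundles on curves of genus one}

The following is due to Atiyah \cite{AtiyahE} and Oda \cite{Oda} for elliptic curves, and to Drozd and Greuel \cite{DG} for cycles; see also \cite{BBDG}.

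\begin{theorem}\label{thm-bundles}
Let $E$ be a smooth elliptic curve or a cycle of rational curves. Then every indecomposable vector bundle on $E$ is isomorphic to $p_*(\Lc\otimes_\C\JJ)$, where $p:E'\to E$ is a connected finite \'etale cover, $\Lc$ is a line bundle on $E'$, and $\JJ$ is a unipotent local system on $E'$.
\end{theorem}

\subsection{Duality on a resolution}

For $\Fc=\Oc_S$, the following is Laufer's duality \cite{Laufer}. In general, it follows in the same way from Serre duality between $H^1(S,\Fc)$ and $H^1_E(S,\Fc^\vee\otimes\Omega^2_S)$; see \cite{Wahl75}.

\begin{theorem}\label{thm-duality}
Let $S$ be a resolution of a singularity $X$, let $\Fc$ be a vector bundle on $S$, and put $\Gc:=\Fc^\vee\otimes\Omega^2_S$. Then $(\xi,\sigma)\mapsto\Res_X\langle\xi,\sigma\rangle$ is a perfect pairing between the finite-dimensional spaces
$$
{\rm Im}\big(H^1(S,\Fc)\to H^1(U,\Fc)\big)\quad\text{and}\quad H^0(U,\Gc)/H^0(S,\Gc).
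$$
\end{theorem}

\end{document}
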